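\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\UU}{{\mathbb U}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\sA}{{\mathcal A}}
\newcommand{\sB}{{\mathcal B}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sS}{{\mathcal S}}
\newcommand{\sY}{{\mathcal Y}}
\newcommand{\sZ}{{\mathcal Z}}
\newcommand{\bY}{{\mathbf Y}}
\newcommand{\bZ}{{\mathbf Z}}
\newcommand{\Aut}{\operatorname{Aut}}
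\newcommand{\td}{\operatorname{td}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\spn}[1]{\langle #1\rangle}

\title{A B\'ezout theorem for moving subvarieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
On a projective manifold of Picard number one, we prove that the members of two basepoint free families of codimensions $r$ and $s$ always meet once the dimension exceeds an explicit bound of order $rs\log(2rs)$. If, in one of the families, the members through a general point form an irreducible family, the bound is $rs$, and Grassmannians show that this is optimal. For arbitrary Picard number, disjointness yields a hypersurface disjoint from a moving subvariety of bounded codimension. For tori with trivial normal bundle in a simply-connected manifold we obtain a linear bound, which is an analogue of a theorem of Hwang and Weiss with no symplectic form.
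\end{abstract}

\bigskip
\noindent {\sc Keywords.} B\'ezout theorem, basepoint free family, Picard number one, trivial normal bundle, webs of tori, subnormal subgroups

\medskip
\noindent {\sc AMS Classification.} 14C17, 14M07, 14J40, 20D35

\section{Introduction}

Our main result is the following B\'ezout theorem. Roughly, a family of subvarieties covering $X$ is \emph{basepoint free} if no point lies on more members than a general point does. It is \emph{univalent} if the members through a general point form an irreducible family. Precise meanings are given in Definition \ref{d.family}. For positive integers $r$ and $s$, put
$$c(r,s):=4rs\,\lceil 3\log (2rs)\rceil .$$

\begin{theorem}\label{t.main}
Let $X$ be a normal $\mathbb Q$-factorial projective variety and let $\sY,\sZ$ be basepoint free families on $X$ of codimensions $r,s\geq 1$. Set $c=rs$ if at least one of them is univalent, and $c=c(r,s)$ otherwise. If some member of $\sY$ is disjoint from some member of $\sZ$, then $X$ has a basepoint free family $\sS$ of codimension at most $c$ and a hypersurface disjoint from a general member of $\sS$.

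In particular, if $X$ has Picard number one and $\dim X>c$, then every member of $\sY$ meets every member of $\sZ$.
\end{theorem}

The bound $rs$ is attained, for all $r$ and $s$, by the Grassmannian of $r$-planes in $\C^{r+s}$ (Example \ref{e.grass}). We do not know whether the logarithm is needed when neither family is univalent.

For divisors, disjointness is governed by the Hodge index theorem: disjoint moving divisors come from a map to a curve (see \cite{To} and \cite{BPS} for refinements). In higher codimension one wants to know when disjointness still forces a special divisor or a fibration. Beauville's question on Lagrangian tori (Question 6 in \cite{Be}) is of this kind, since such a torus is disjoint from its small deformations. Hwang and Weiss \cite{HW} answered it by producing a hypersurface disjoint from a deformation of the torus. A related question for Calabi--Yau manifolds is studied in Section 3 of \cite{BD}.

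The B\'ezout theorems known to us in arbitrary codimension require either a special ambient space or an ampleness hypothesis. See \cite{HLL} and \cite{MOS} for rational homogeneous spaces, \cite{De} and \cite{DM} for abelian varieties, and Chapters 7 and 8 of \cite{La} for ample bundles. Theorem \ref{t.main} requires neither.

If one family is univalent, we can also allow base points and arbitrary singularities. The failure of B\'ezout's theorem then always comes from a variety of dimension at most $rs$.

\begin{theorem}\label{t.structure}
Let $\sY,\sZ$ be covering families of codimensions $r,s$ on a projective variety $X$, at least one of them univalent. Then there exist a nonempty Zariski open subset $X^o\subset X$ and a morphism $\varphi:X^o\to B$ with $\dim B\leq rs$, such that a member of $\sY$ meets a member of $\sZ$ whenever both meet the same fiber of $\varphi$.
\end{theorem}

Here are some concrete consequences. A submanifold is \emph{unobstructed} if the Hilbert scheme is smooth at the corresponding point.

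\begin{corollary}\label{c.main}
Let $X$ be a projective manifold of Picard number one and dimension $n$.
\begin{enumerate}
\item If $n>c(r,s)$, then two unobstructed submanifolds of codimensions $r$ and $s$ with globally generated normal bundles meet.
\item If $n>c(r,r)$, then such a submanifold $Y$ of codimension $r$ satisfies $c_r(N_{Y/X})\neq 0$. In particular, its normal bundle is not trivial.
\item Let $\sE,\sF$ be globally generated vector bundles of ranks $r,s$. If $n>rs$, then any nonempty zero locus of a section of $\sE$ meets any nonempty zero locus of a section of $\sF$. If $n>r^2$, then the zero locus of every section of $\sE$ is connected or empty.
\item Let $\sY$ be a univalent basepoint free family of codimension $r$, and let $n>r^2s$. Then there is a Zariski closed subset $\Sigma\subsetneq X$ such that every member of $\sY$ meets every subvariety of codimension $s$ not contained in $\Sigma$.
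\end{enumerate}
\end{corollary}

For connectedness criteria in low codimension in terms of Chern classes, compare \cite{BLV}. For trivial normal bundles the bound in Theorem \ref{t.main} must still be at least quadratic (Example \ref{e.singer}). For tori, however, there is a linear bound.

\begin{theorem}\label{t.tori}
Let $X$ be a simply-connected projective manifold and let $A\subset X$ be an unobstructed torus of codimension $r\geq1$ with trivial normal bundle. If $\dim X\geq 2r$, then $X$ has a hypersurface disjoint from a subtorus, of dimension at least $\dim X-2r+1$, of a general deformation of $A$. In particular, $X$ has Picard number at least two.
\end{theorem}

A Lagrangian torus has $\dim X=2r$. Thus for simple tori the main theorem of \cite{HW} holds with no symplectic form. For non-simple Lagrangian tori, the conclusion of \cite{HW} is stronger than ours.

The proofs of Theorems \ref{t.main} and \ref{t.structure} have an algebraic part and a combinatorial part. If general members are disjoint, then two members through a general point have a common conormal vector. Such vectors span a subsheaf of the cotangent sheaf. It need not be integrable, as contact manifolds show. The algebraic part, Theorem \ref{t.hull}, nevertheless extracts rational functions from it, and these are constant along the components of the intersection of any set of members that suffices to span the subsheaf. The combinatorial part, Section \ref{s.grids}, shows that about $s$ members of $\sY$ and $r$ members of $\sZ$ suffice. Theorem \ref{t.tori} is proved separately, in Section \ref{s.tori}.

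\bigskip
\noindent {\bf Conventions}

\noindent 1. Varieties are complex and irreducible, and manifolds are connected. Members of a family may be reducible. A subtorus is a translate of a connected closed complex subgroup.

\noindent 2. Logarithms are natural. Finite sets carry the uniform probability measure.

\section{A result on differentials of field extensions}

No projective geometry is involved in this section. We use generic points in the sense of Weil \cite{We}. The translation of algebraic dependence into linear dependence of differentials is classical (cf.\ \cite{In}).

\begin{notation}\label{n.fields}
Fix an algebraically closed field $\UU\supset\C$ of infinite transcendence degree. A \emph{small field} is a subfield of $\UU$ that contains $\C$ and has finite transcendence degree over it. A \emph{point} is a $\UU$-point of a complex variety, viewed as a finite tuple of affine coordinates. For a small field $L$, write $\overline L$ for its algebraic closure in $\UU$, and $\td(a/L)$ for the transcendence degree of $L(a)$ over $L$. Two points are \emph{conjugate over} $L$ if they lie in one orbit of $\Aut(\UU/L)$, that is, if they have the same locus over $L$. Points $a_1,\dots,a_m$ are \emph{independent over} $L$ if $\td(a_1,\dots,a_m/L)=\sum_i\td(a_i/L)$.

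Given an algebraically closed small field $k$, let $\spn a\subset\Omega_{\UU/k}$ be the $\UU$-span of the differentials of the elements of $k(a)$. Define $\spn L$ likewise. An automorphism $\sigma$ of $\UU$ over $\C$ with $\sigma(k)=k$ acts semilinearly on $\Omega_{\UU/k}$, and $\sigma\spn a=\spn{\sigma a}$.
\end{notation}

We will use three standard facts.
\begin{itemize}
\item[(F1)] We have $\dim\spn a=\td(a/k)$ and $\spn{a,b}=\spn a+\spn b$. Hence $a_1,\dots,a_m$ are independent over $L\supset k$ if and only if the images of the spaces $\spn{a_i}$ in $\Omega_{\UU/k}/\spn L$ are linearly independent.
\item[(F2)] Given $a$, $b$ and $L$, some $\overline L$-conjugate of $a$ is independent from $b$ over $L$.
\item[(F3)] Any two such conjugates are conjugate over $\overline{L(b)}$.
\end{itemize}
Indeed, the conjugates in (F2) are the generic points over $\overline{L(b)}$ of the locus of $a$ over $\overline L$.

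The proof of the next theorem is a field-theoretic form of the maximal chain argument behind Campana's quotients \cite{Ca}.

\begin{theorem}\label{t.hull}
Let $x$ be a point and let $D\subset\spn x$ be a subspace preserved by $\Aut(\UU/\overline{k(x)})$. Let $\Gamma\subset\Aut(\UU/k)$ be the stabilizer of $D$ and put
$$E:=\bigcap_{\gamma\in\Gamma}\overline{k(\gamma x)}.$$
Then $D\subset\spn E$. Moreover, $E\subset\overline{k(t)}$ for every point $t$ such that $\Aut(\UU/k(t))$ preserves $D$.
\end{theorem}

\begin{proof}
Choose $b\in\Gamma x$ for which $m:=\td(b/k(x))$ is maximal. Then $\td(b'/k(x'))\leq m$ for all $b',x'\in\Gamma x$. Let $\Sigma$ be the locus of $b$ over $\overline{k(x)}$ and let $F\subset \overline{k(x)}$ be the smallest field of definition of $\Sigma$ containing $k$. Then $b$ and $x$ are independent over $F$. Since $b\in\Gamma x$, we have $D\subset\spn b$. By (F1),
$$D\subset\spn x\cap\spn b\subset\spn F.$$

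We claim that $F\subset E$. Let $x'\in\Gamma x$. By (F2), there is a $\overline{k(x)}$-conjugate $b'$ of $b$ independent from $x'$ over $k(x)$. It lies in $\Gamma x$ by the assumption on $D$. Thus
$$m=\td(b'/k(x,x'))\leq\td(b'/k(x'))\leq m.$$
The loci of $b'$ over $\overline{k(x)}$, $\overline{k(x,x')}$ and $\overline{k(x')}$ are therefore irreducible of dimension $m$. The second is contained in the other two, so all three equal $\Sigma$. Hence $F\subset\overline{k(x')}$, which proves the claim.

Finally, let $t$ be as stated. Then $\Aut(\UU/k(t))\subset\Gamma$ preserves $E$. If $E$ contained one element transcendental over $k(t)$, it would contain all of them. This is impossible because $E$ is small.
\end{proof}

We also record the principle underlying Harder--Narasimhan filtrations. A real function $f$ on the subspaces of a finite-dimensional vector space is \emph{supermodular} if
$$f(W+W')+f(W\cap W')\geq f(W)+f(W').$$
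Examples are $\pm\dim W$ and the indicator function of the condition $W\supset W_0$, for a fixed $W_0$. Nonnegative linear combinations of these are again supermodular.

\begin{lemma}\label{l.HN}
A supermodular function with finitely many values has a maximizer containing all the other maximizers.
\end{lemma}

\begin{proof}
By the defining inequality, the sum of two maximizers is a maximizer.
\end{proof}

\section{Families of subvarieties}

\begin{definition}\label{d.family}
A \emph{covering family} $\sY$ on a projective variety $X$ consists of a quasi-projective variety $K$ and a closed subvariety $U\subset K\times X$ such that the projection $\rho:U\to K$ is surjective and the projection $\mu:U\to X$ is dominant. Its \emph{members} are the sets $\mu(\rho^{-1}(y))$, $y\in K$. Its \emph{codimension} is that of a general member, namely $\dim X+\dim K-\dim U$. The family is
\begin{enumerate}
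\item \emph{basepoint free} if every fiber of $\mu$ has dimension at most $\dim U-\dim X$;
\item \emph{univalent} if a general fiber of $\mu$ is irreducible.
\end{enumerate}
\end{definition}

Condition (1) is a slight weakening of the flatness condition of Fulger and Lehmann \cite{FL}. Note that $K$ need not be complete and $\mu$ need not be surjective. A web in the sense of \cite{HW} becomes basepoint free after shrinking $K$.

\begin{notation}\label{n.sheets}
Let $\sY$ and $\sZ$ be covering families, given by $U\subset K\times X$ and $U'\subset K'\times X$. Fix a generic point $x\in X(\UU)$ and put
$$\sG:=\Aut(\UU/\C(x)),\qquad \sG^o:=\Aut(\UU/\overline{\C(x)}).$$
Let $\bY$ be the set of $y\in K(\UU)$ such that $(y,x)$ is a generic point of $U$. Define $\bZ$ likewise. Each of these sets is one $\sG$-orbit and a finite union of $\sG^o$-orbits, which we call its \emph{sheets}. A family is univalent exactly when it has one sheet.

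Points are called \emph{free} if they are independent over $\C(x)$. By (F2) and (F3), there are free tuples with entries in any prescribed sheets, and such a tuple is unique up to $\sG^o$.

A \emph{base field} is an algebraically closed field $k$ with $\C\subset k\subset\overline{\C(x)}$ which is preserved by $\sG$. Given a base field, we work in $\Omega_{\UU/k}$, on which $\sG$ acts. Put
$$T:=\spn x,\qquad V_t:=T\cap\spn t,\qquad D(y,z):=\spn y\cap\spn z .$$
For $k=\C$ and $y\in\bY$, the space $V_y$ is the conormal space at $x$ of the member given by $y$. Its dimension is the codimension of $\sY$.
\end{notation}

\begin{lemma}\label{l.base}
A base field $k$ is the algebraic closure of $k\cap\C(x)$.
\end{lemma}

\begin{proof}
All $\C(x)$-conjugates of an element of $k$ lie in $k$. So do the coefficients of its minimal polynomial over $\C(x)$.
\end{proof}

\begin{lemma}\label{l.free}
If $t=(t_1,\dots,t_m)$ is a free tuple, then $V_t=\sum_iV_{t_i}$. If $(y,z)$ is a free pair, then $D(y,z)=V_y\cap V_z$. This space is zero if and only if $y$ and $z$ are independent over $k$.
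\end{lemma}

\begin{proof}
By (F1), a sum $\sum v_i$ with $v_i\in\spn{t_i}$ lies in $T$ only if each $v_i$ does. This gives the first two statements. The third is (F1) with $L=k$.
\end{proof}

Choose a basis of $T$ consisting of differentials of elements of $\C(x)$. Subspaces of $T$ then become points of Grassmannians, compatibly with the action of $\sG$. Thus it makes sense to say that a point is free from a subspace. A subspace preserved by $\Aut(\UU/L)$, where $L\supset\C(x)$, has coordinates in $L$.

For a sheet $\beta$ of $\bZ$, let $D(y,\beta)$ be the sum of the spaces $D(y,z)$ over all $z\in\beta$ free from $y$. Define $D(\alpha,z)$ likewise for a sheet $\alpha$ of $\bY$.

\begin{lemma}\label{l.generic}
Let $W\subset T$ be a subspace and let $\beta$ be a sheet of $\bZ$.
\begin{enumerate}
\item If $y\in\bY$ and $z\in\beta$ is free from $(y,W)$, then $D(y,z)\subset W$ implies $D(y,\beta)\subset W$.
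\item Let $D_z\subset T$ be subspaces depending $\sG$-equivariantly on $z\in\bZ$. If $D_z\subset W$ for one $z\in\beta$ free from $W$, then $D_z\subset W$ for all $z\in\beta$.
\end{enumerate}
The same holds with $\bY$ and $\bZ$ exchanged.
\end{lemma}

\begin{proof}
In (1), put $L=\C(x,y)$ and $W'=D(y,z)$. In (2), put $L=\C(x)$ and $W'=D_z$. In both cases $W'$ has coordinates in $L(z)$, so it is independent from $W$ over $L$. It is thus generic over $\overline{L(W)}$ in its locus over $\overline L$. Containment in $W$ is a closed condition defined over $L(W)$. Hence every $\overline L$-conjugate of $W'$ is contained in $W$. This proves (2), and by (F3) it proves (1).
\end{proof}

\section{Grids}\label{s.grids}

We keep Notation \ref{n.sheets}, with a base field $k$.

\begin{definition}\label{d.grid}
A \emph{grid} is a free tuple $t=(y_1,\dots,y_p,z_1,\dots,z_q)$ with $y_i\in\bY$ and $z_j\in\bZ$. It \emph{spans} a subspace $D\subset T$ if $D$ is the sum of some of the spaces $D(y_i,z_j)$.
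\end{definition}

\begin{proposition}\label{p.field}
If a grid $t$ spans a $\sG$-stable subspace $D\subset T$, then there is a base field $E$ with $k\subset E\subset\overline{k(t)}$ and $D\subset\spn E\subset V_t$.
\end{proposition}

\begin{proof}
The definition of $D(y_i,z_j)$ does not involve $x$. Therefore $\Aut(\UU/k(t))$ preserves $D$. Theorem \ref{t.hull} gives an algebraically closed field $E\subset\overline{k(x)}\cap\overline{k(t)}$ with $D\subset\spn E\subset V_t$. The group $\sG$ preserves $k$ and $D$, so it normalizes $\Gamma$. Since it also fixes $x$, it preserves $E$.
\end{proof}

It remains to find a small grid spanning a nonzero $\sG$-stable subspace.

\begin{proposition}\label{p.univalent}
Put $r=\dim V_y$ and $s=\dim V_z$ for $y\in\bY$, $z\in\bZ$. Assume that $\sZ$ is univalent and that $D(y,z)\neq0$ for some free pair. Then there exist a $\sG$-stable subspace $D\subset T$, a grid $t$ spanning it and integers $r_1,s_1\geq 1$ such that
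$$\dim(V_y\cap D)\geq r_1,\quad \dim(V_z\cap D)\geq s_1,\quad \dim V_t\leq rs-(r-r_1)(s-s_1).$$
\end{proposition}

\begin{proof}
Let $D_y\subset V_y$ be the sum of the $D(y,z)$ over all $z\in\bZ$ free from $y$, and define $D_z\subset V_z$ likewise. Their dimensions $r_1$ and $s_1$ are positive and do not depend on $y$ and $z$. The space $D:=\sum_yD_y=\sum_zD_z$ is $\sG$-stable, and the first two inequalities hold.

Fix $z\in\bZ$. Suppose that $(z,y_1,\dots,y_{i})$ is free and that $W=\sum_{l\leq i}D(y_l,z)$ is not all of $D_z$. Choose a sheet $\alpha$ with $D(\alpha,z)\not\subset W$, and choose $y_{i+1}\in\alpha$ free from $(z,y_1,\dots,y_i)$. By Lemma \ref{l.generic} (1), $D(y_{i+1},z)\not\subset W$. After $p\leq s_1$ steps, we obtain
$$D_z=\sum_{i=1}^pD(y_i,z)\subset\sum_{i=1}^pD_{y_i}.$$
The point $z$ is free from the right-hand side and $\bZ$ is a single sheet. So Lemma \ref{l.generic} (2) gives $D=\sum_{i=1}^pD_{y_i}$.

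The same procedure yields a free tuple $(y,z_1,\dots,z_q)$ with $q\leq r_1$ and $D_y=\sum_jD(y,z_j)$. Since $\bZ$ is a single sheet, all free tuples in $\bY\times\bZ^q$ are $\sG$-conjugate. Hence this equality holds for all of them. Now choose $z_1,\dots,z_q$ so that $t=(y_1,\dots,y_p,z_1,\dots,z_q)$ is a grid. Then $D=\sum_{i,j}D(y_i,z_j)$.

By Lemma \ref{l.free}, $V_t=\sum_iV_{y_i}+\sum_jV_{z_j}$. The first sum has dimension at most $s_1r$. It contains $D$, and hence an $s_1$-dimensional subspace of each $V_{z_j}$. Thus
$$\dim V_t\leq s_1r+r_1(s-s_1)=rs-(r-r_1)(s-s_1).$$
\end{proof}

When both families have several sheets, the members needed to span $D_y$ depend on $y$, and the number of sheets is not bounded in terms of $r$ and $s$. We discard the conormal directions that occur rarely and then choose the grid at random.

\begin{proposition}\label{p.general}
Put $r=\dim V_y$ and $s=\dim V_z$. Assume that $D(y,z)\neq0$ for all free pairs in $\bY\times\bZ$. Then some grid $t$ with $\dim V_t\leq c(r,s)$ spans a nonzero $\sG$-stable subspace of $T$.
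\end{proposition}

\begin{proof}
Let $\mathsf A$ and $\mathsf B$ be the sets of sheets of $\bY$ and $\bZ$. For a $\sG$-stable subset $R\subset\mathsf A\times\mathsf B$ and for $y\in\alpha$, $z\in\beta$, put
$$D_y^R:=\sum_{\beta':\,(\alpha,\beta')\in R}D(y,\beta'),\qquad D_z^R:=\sum_{\alpha':\,(\alpha',\beta)\in R}D(\alpha',z).$$
The number
$$v(R):=\frac{|R|}{|\mathsf A\times\mathsf B|}-\frac{\dim D^R_y}{2r}-\frac{\dim D^R_z}{2s}$$
does not depend on $y$ and $z$. Since $v(\mathsf A\times\mathsf B)\geq0=v(\emptyset)$, we can fix a nonempty $R$ maximizing $v$. We drop it from the notation. The space $D:=\sum_yD_y=\sum_zD_z$ is nonzero and $\sG$-stable.

\medskip
\emph{Step 1.} We claim that for $y\in\alpha$ and any subspace $W\subset D_y$,
\begin{equation}\label{e.escape}
\Prob_\beta\big[(\alpha,\beta)\in R,\ D(y,\beta)\not\subset W\big]\geq\frac{\dim D_y-\dim W}{2r}.
\end{equation}
This says that $D_y$ maximizes, among its own subspaces, the supermodular function
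$$f_y(W):=\Prob_\beta\big[(\alpha,\beta)\in R,\ D(y,\beta)\subset W\big]-\frac{\dim W}{2r}.$$
Let $W_y$ be the largest maximizer (Lemma \ref{l.HN}). It depends $\sG$-equivariantly on $y$. Hence
$$R':=\{(\alpha,\beta)\in R:\ D(y,\beta)\subset W_y\mbox{ for }y\in\alpha\}$$
is well defined and $\sG$-stable. We have $D_y^{R'}\subset W_y$ and $D_z^{R'}\subset D_z$. As $\sG$ is transitive on $\mathsf A$, it follows that
$$0\geq v(R')-v(R)\geq f_y(W_y)-f_y(D_y).$$
This proves \eqref{e.escape}. The symmetric statement holds with $s$ in place of $r$.

\medskip
\emph{Step 2.} Put $\kappa=\lceil3\log(2rs)\rceil$, $p=2\kappa s$ and $q=2\kappa r$. Fix $y\in\alpha$. Choose sheets $\beta_1,\dots,\beta_q$ independently at random, and choose $z_j\in\beta_j$ with $(y,z_1,\dots,z_q)$ free. Put
$$W_j:=\sum_{l\leq j,\ (\alpha,\beta_l)\in R}D(y,z_l).$$
The codimension $e_j$ of $W_j$ in $D_y$ depends only on the sheets, because the tuple is unique up to $\sG^o$. Given $\beta_1,\dots,\beta_j$, the probability that $e_{j+1}<e_j$ is at least $e_j/2r$, by \eqref{e.escape} and Lemma \ref{l.generic} (1). So the expectation of $e_q$ is at most $r(1-1/2r)^q$, and
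\begin{equation}\label{e.fail}
\Prob[W_q\neq D_y]\leq re^{-\kappa}.
\end{equation}
Symmetrically, $p$ random sheets of $\bY$ fail to span a given $D_z$ in this way with probability at most $se^{-\kappa}$.

\medskip
\emph{Step 3.} Put $D_\beta:=\sum_{z\in\beta}D_z$. The function
$$W\mapsto\Prob_\beta[D_\beta\subset W]-\frac{\dim W}{\dim D}$$
on the subspaces of $D$ is supermodular and $\sG$-invariant. Its largest maximizer is $\sG$-stable, so it contains either all of the $D_\beta$ or none. In both cases the maximum is at most $0$. Thus for every $W\subsetneq D$,
\begin{equation}\label{e.proper}
\Prob_\beta[D_\beta\not\subset W]\geq1-\frac{\dim W}{\dim D}\geq\frac1{\dim W+1}.
\end{equation}

Take a free tuple $(y_1,\dots,y_p,z)$ in independent random sheets $\alpha_1,\dots,\alpha_p,\beta$, and put $W=\sum_iD_{y_i}$. By Step 2 and Lemma \ref{l.generic} (2), we have $\Prob[D_\beta\not\subset W]\leq se^{-\kappa}$. Since $\dim W\leq pr$, inequality \eqref{e.proper} gives
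$$\Prob[W\neq D]\leq(pr+1)se^{-\kappa}.$$
From $\kappa\leq3rs$ we get $pr\leq6(rs)^2$, while $e^\kappa\geq8(rs)^3$. So this probability is less than one, and we can fix a free tuple $(y_1,\dots,y_p)$ with $\sum_iD_{y_i}=D$.

Complete it to a grid $t$ by points $z_1,\dots,z_q$ in random sheets. By \eqref{e.fail}, the probability that some $D_{y_i}$ is not spanned is at most $pre^{-\kappa}<1$. Hence some such grid spans $D$. Finally, $\dim V_t\leq pr+qs=c(r,s)$ by Lemma \ref{l.free}.
\end{proof}

\section{Intersections of moving subvarieties}

\begin{lemma}\label{l.bpf}
Assume that $\sY$ and $\sZ$ are basepoint free and let $t$ be a grid. Then the locus $P$ of $(t,x)$ over $\C$ is a basepoint free family, parametrized by the locus $K_t$ of $t$. Its codimension is $\dim V_t$, computed with $k=\C$.
\end{lemma}

\begin{proof}
Since $X$ is projective, $P\to K_t$ is surjective. The codimension is $\dim\spn x+\dim\spn t-\dim\spn{x,t}=\dim V_t$. Each fiber of $P\to X$ lies in a product of $p$ fibers of $U\to X$ and $q$ fibers of $U'\to X$. So its dimension is at most
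$$p(\dim U-\dim X)+q(\dim U'-\dim X).$$
As $t$ is free, this number equals $\td(t/\C(x))=\dim P-\dim X$.
\end{proof}

\begin{proposition}\label{p.hypersurface}
Let $X,\sY,\sZ$ and $c$ be as in Theorem \ref{t.main}. Assume that every free pair in $\bY\times\bZ$ is dependent over $\C$. Then $X$ has a basepoint free family $\sS$ of codimension at most $c$ and a hypersurface disjoint from its general member. If $X$ has Picard number one, then $\dim X\leq c$.
\end{proposition}

\begin{proof}
Take $k=\C$. By Lemma \ref{l.free} and Proposition \ref{p.univalent} or \ref{p.general}, some grid $t$ with $\dim V_t\leq c$ spans a nonzero $\sG$-stable subspace. Proposition \ref{p.field} gives a base field $E\neq\C$ contained in $\overline{\C(t)}$. By Lemma \ref{l.base}, there is a nonconstant rational function $f$ on $X$ such that $f(x)$ is algebraic over $\C(t)$.

Let $\sS$ be the family $P\subset K_t\times X$ of Lemma \ref{l.bpf}, and let $H$ be a component of the divisor of zeros of $f$. Let $Q$ be a component of the preimage of $H$ in $P$. Since $H$ is $\mathbb Q$-Cartier, $Q$ has codimension one. Since $\sS$ is basepoint free, $Q$ dominates $H$. So the pull-back of $f$ is a nonzero element of the maximal ideal of $\mathcal O_{P,Q}$.

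If $Q$ dominated $K_t$, this local ring would contain the field $\C(K_t)$. Then $f$, being algebraic over that field, would be a unit. Thus no $Q$ dominates $K_t$, and $H$ is disjoint from a general member of $\sS$.

If the Picard number is one, then $H$ is ample. A general member of $\sS$ is then finite, so $\dim X\leq c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main}]
The pairs of members that meet form a Zariski closed subset $I\subset K\times K'$, and $I\neq K\times K'$ by assumption. Every $(y,z)\in\bY\times\bZ$ lies in $I(\UU)$, while $y$ and $z$ are generic in $K$ and $K'$. So they are dependent over $\C$, and Proposition \ref{p.hypersurface} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.structure}]
Say that $\sZ$ is univalent. For a base field $k$, let $r(k)$ and $s(k)$ be the dimensions of $V_y$ and $V_z$ computed over $k$. Among the base fields satisfying
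\begin{equation}\label{e.budget}
\td(k/\C)+r(k)s(k)\leq rs,
\end{equation}
which include $\C$, choose $k$ of maximal transcendence degree. Let $(y,z)$ be a free pair. We claim that $y$ and $z$ are independent over $k$.

Otherwise, Propositions \ref{p.univalent} and \ref{p.field} give $D$, $r_1$, $s_1$ and a base field $E\supsetneq k$ with $D\subset\spn E\subset T$ and
$$\td(E/k)\leq r(k)s(k)-(r(k)-r_1)(s(k)-s_1).$$
Since $\Omega_{\UU/E}=\Omega_{\UU/k}/\spn E$ and $\spn E\subset T$, the space $V_y$ computed over $E$ is $(V_y+\spn E)/\spn E$. Thus $r(E)\leq r(k)-r_1$, and similarly $s(E)\leq s(k)-s_1$. So $E$ satisfies \eqref{e.budget}. This contradiction proves the claim.

Let $\varphi:X^o\to B$ be a model of the inclusion $k\cap\C(x)\subset\C(x)$. By Lemma \ref{l.base}, $k$ is the algebraic closure of $\C(B)$, and $\dim B\leq rs$ by \eqref{e.budget}. Let $U_o\subset U$ and $U'_o\subset U'$ be the preimages of $X^o$. After shrinking $B$ and $X^o$, both are flat over $B$. The field $\C(B)$ is algebraically closed in $\C(X)$, which is algebraically closed in $\C(U')$ by univalence. Hence the generic fiber of $U'_o\to B$ is geometrically irreducible, and $U_o\times_BU'_o$ is irreducible.

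Choose a $\overline{k(y)}$-conjugate $x_1$ of $x$ independent from $z$ over $k(y)$. Then choose a $\overline{k(z)}$-conjugate $x_2$ of $x$ independent from $(y,x_1)$ over $k(z)$. By the claim, $(y,x_1)$ and $(z,x_2)$ are independent over $k$, so together they form a generic point of $U_o\times_BU'_o$. Its image $(y,z)$ lies in the closed set $I\subset K\times K'$ of pairs of members that meet. Therefore all of $U_o\times_BU'_o$ maps into $I$, which is the assertion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c.main}]
(1) Let $Y$ be unobstructed with globally generated normal bundle. Over a sufficiently small Zariski open neighborhood of $[Y]$ in the Hilbert scheme, the evaluation map of the universal family is smooth. So $Y$ is a member of a basepoint free family, and Theorem \ref{t.main} applies.

(2) If $c_r(N_{Y/X})=0$, then a general section of $N_{Y/X}$ vanishes nowhere. A small deformation of $Y$ in this direction is disjoint from $Y$, contradicting (1).

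(3) The variety $U=\{(\sigma,\xi)\in H^0(X,\sE)\times X:\sigma(\xi)=0\}$ is a vector bundle over $X$. Over its image $K\subset H^0(X,\sE)$, it is a univalent basepoint free family of codimension at most $r$, whose members are the nonempty zero loci. If the codimension is zero, all members equal $X$. So the first statement follows from Theorem \ref{t.main}. For the second, replace $K$ by the base of the Stein factorization of $U\to K$. The members are now the connected components of the zero loci, and any two of them meet by Theorem \ref{t.main}.

(4) Let $(y_0,\dots,y_s)$ be a free tuple in $\bY$. For $1\leq i\leq s$, the tuple $t=(y_0,\dots,y_{i-1})$ defines a basepoint free family of codimension at most $rs$, by Lemma \ref{l.bpf}. Since $\sY$ is univalent, all free pairs for this family and $\sY$ are $\sG$-conjugate to $(t,y_i)$. As $n>r^2s$, Proposition \ref{p.hypersurface} shows that $t$ and $y_i$ are independent over $\C$. Thus $V_{y_0},\dots,V_{y_s}$ are linearly independent.

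It follows that each point $\xi$ outside a Zariski closed subset $\Sigma\subsetneq X$ lies on $s+1$ members such that $\rho$ is a submersion of manifolds at the corresponding points of $U$ and the conormal spaces at $\xi$ are linearly independent. Given $Z\not\subset\Sigma$ of codimension $s$, take a smooth point $\xi$ of $Z$ outside $\Sigma$. The conormal space of $Z$ at $\xi$ has dimension $s$, so it meets one of these $s+1$ spaces trivially. The corresponding member is transversal to $Z$ at $\xi$, and all nearby members meet $Z$. Meeting $Z$ is a Zariski closed condition on $K$, so every member meets $Z$.
\end{proof}

\begin{example}\label{e.grass}
Let $X$ be the Grassmannian of $r$-planes $\Lambda\subset\C^{r+s}$, which has dimension $rs$. For a hyperplane $\Pi$ and a vector $v\neq0$, the conditions $\Lambda\subset\Pi$ and $v\in\Lambda$ define univalent basepoint free families of codimensions $r$ and $s$. Two such members are disjoint when $v\notin\Pi$. Moreover, any two distinct points of $X$ lie on two disjoint members, so $\varphi$ in Theorem \ref{t.structure} must be injective. Thus the bound $rs$ is optimal in Theorems \ref{t.main} and \ref{t.structure}. It is also optimal in Corollary \ref{c.main} (3), because these members are zero loci of sections of globally generated bundles of ranks $r$ and $s$.
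\end{example}

\begin{example}\label{e.singer}
Let $r-1$ be a prime power and let $n=r^2-r+1$. By Singer's theorem \cite{Si}, there is a set $\Delta\subset\Z/n$ of $r$ elements whose differences exhaust $\Z/n$. The quotient $X$ of $(\PP^1)^n$ by the cyclic shift is $\mathbb Q$-factorial of Picard number one. A general fiber of the projection to $(\PP^1)^\Delta$ is disjoint from all its nontrivial shifts. So it embeds in the smooth locus of $X$ with trivial normal bundle. These fibers form a basepoint free family of codimension $r$ with disjoint general members, in dimension $r^2-r+1$.
\end{example}

\begin{example}
Univalence cannot be dropped from Theorem \ref{t.structure}. Let $X$ be the quotient of $\PP^1\times(\PP^1)^d$ by $(w,u_1,\dots,u_d)\mapsto(\zeta w,u_2,\dots,u_d,u_1)$, where $\zeta$ is a primitive $d$-th root of unity. Let $\sY=\sZ$ consist of the images of the fibers of $(w,u_1)$, so that $r=s=2$. Two distinct points of $X$ with $w\neq0,\infty$ lie on two disjoint members. Hence $\dim B\geq d+1$.
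\end{example}

\section{Webs of tori}\label{s.tori}

Throughout this section, $X$, $A$ and $r$ are as in Theorem \ref{t.tori}. The idea of applying the following theorem (Satz 2 of \cite{Wi}) to the monodromy of a web of tori is due to Hwang and Weiss \cite{HW}. In place of their symplectic argument, we adapt the proof of Zenkov's theorem on intersections of abelian subgroups (\cite{Ze}; see also Theorem 2.18 of \cite{Is}).

\begin{theorem}[Wielandt]\label{t.Wielandt}
A subgroup $J$ of a finite group $H$ is subnormal in $H$ if it is subnormal in $\langle J,hJh^{-1}\rangle$ for every $h\in H$.
\end{theorem}

\begin{notation}
Let $U\subset K\times X$ be the family of deformations of $A$. Shrink $K$ so that $K$ is smooth, $\rho$ is a smooth family of tori $A_y$ and $\mu$ is \'etale. Two general members are disjoint, since the normal bundle is trivial.

Let $\pi:\widetilde X\to X$ be the normalization of $X$ in the Galois closure of $\C(U)/\C(X)$, with Galois group $G$. By Zariski's main theorem, the normalization $\widetilde U$ of $U$ in this field is a Zariski open subset of $\widetilde X$. The induced morphism $\psi:\widetilde U\to K$ is proper. Let $\sA$ be the foliation of $\widetilde X$ by its fibers, regarded as a subspace of the generic tangent space. For $g\in G$, the foliation $\sA\cap g\sA$ is given by the fibers of the proper morphism
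$$\psi_g:=(\psi,\psi\circ g^{-1}):\widetilde U\cap g\widetilde U\to K\times K.$$
By a general leaf of $\sA\cap g\sA$ we mean a component of a general nonempty fiber of $\psi_g$.

For a foliation $\sF$ of $\widetilde X$, call a prime divisor \emph{horizontal} if its valuation is trivial on the field of rational first integrals of $\sF$. Let $I(\sF)\subset G$ be the subgroup generated by the inertia groups of the horizontal divisors. Then $I(g\sF)=gI(\sF)g^{-1}$, and $\sF\subset\sF'$ implies $I(\sF)\subset I(\sF')$.
\end{notation}

\begin{lemma}\label{l.leaves}
The image under $\pi$ of a general leaf of $\sA\cap g\sA$ is a subtorus of some $A_y$, of dimension at least $\dim X-2r+1$.
\end{lemma}

\begin{proof}
The image of $\psi_g$ consists of pairs of members that meet. Its dimension is therefore at most $2r-1$, which gives the bound.

The morphism $\psi_g$ factors through a finite surjection onto a component $P$ of $U\times_XU$, which is smooth and \'etale over $U$. By generic smoothness, a general nonempty fiber of $P\to K\times K$, say over $(y,y')$, is smooth with trivial normal bundle in the fiber $P_y$ of $P\to K$. The \'etale map $P_y\to A_y$ embeds it in $A_y$. A closed submanifold of a torus with trivial normal bundle has constant Gauss map, so it is a subtorus.
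\end{proof}

\begin{lemma}\label{l.inertia}
The group $I(\sA)$ acts trivially on $\C(U)$ and preserves $\sA\cap g\sA$ for every $g\in G$.
\end{lemma}

\begin{proof}
Let $\sigma$ lie in the inertia group of a divisor horizontal for $\sA$. Since $\psi$ is proper, the generic point of this divisor lies in $\widetilde U$. Since $\mu$ is \'etale, $\sigma$ acts trivially on $\C(U)$. Hence $\sigma$ preserves the algebraic closure of $\C(K)$ in $\C(\widetilde X)$. This field embeds in the residue field of the divisor, so $\sigma$ acts trivially on it. Thus $\sigma$ maps a general leaf $\widetilde A$ of $\sA$ to itself.

Subtori through the origin of a torus do not vary continuously. So by Lemma \ref{l.leaves}, the general leaves of $\sA\cap g\sA$ in $\widetilde A$ map to translates of a single subtorus of $\pi(\widetilde A)$. The restriction of $\sA\cap g\sA$ to $\widetilde A$ is therefore the pull-back by $\pi$ of a foliation of $\pi(\widetilde A)$. It is preserved by $\sigma$, because $\pi\circ\sigma=\pi$.
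\end{proof}

\begin{proposition}\label{p.subnormal}
Let $\sM$ have minimal rank among the foliations $\sA\cap g\sA$, $g\in G$. Then $I(\sM)$ is subnormal in $G$.
\end{proposition}

\begin{proof}
Write $\sM=\sA\cap\sB$ with $\sB$ a conjugate of $\sA$. We prove by induction on $|H|$ that $I(\sM)$ is subnormal in each subgroup $H$ containing $I(\sA)$. For $h\in H$, let $H_h\subset H$ be the subgroup generated by $I(\sA)$ and $hI(\sM)h^{-1}$.

Suppose that $H_h=H$ for some $h$. By Lemma \ref{l.inertia}, the foliation $\sA\cap h\sB$ is preserved both by $I(\sA)$ and by $I(h\sB)\supset hI(\sM)h^{-1}$. So it is preserved by $H$, and
$$\sA\cap h\sB=h^{-1}(\sA\cap h\sB)\subset\sB.$$
Thus $\sA\cap h\sB\subset\sM$, with equality by minimality. It follows that $H$ preserves $\sM$ and normalizes $I(\sM)$.

Suppose now that $H_h\neq H$ for all $h\in H$. By induction, $I(\sM)$ is subnormal in each $H_h$, and hence in $\langle I(\sM),hI(\sM)h^{-1}\rangle$. Theorem \ref{t.Wielandt} shows that it is subnormal in $H$.
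\end{proof}

\begin{proof}[Proof of Theorem \ref{t.tori}]
If $I(\sM)=G$, then $I(\sA)=G$, and $\C(U)=\C(X)$ by Lemma \ref{l.inertia}. So $\mu$ is an open immersion. The closure in $X$ of the preimage of a hypersurface in $K$ is then disjoint from a general $A_y$, whose dimension is $\dim X-r\geq\dim X-2r+1$.

Otherwise, by Proposition \ref{p.subnormal}, $I(\sM)$ lies in a proper normal subgroup $N$ of $G$. Since $X$ is smooth and simply connected, the nontrivial cover $\widetilde X/N\to X$ is branched along some prime divisor $B$. No component of $\pi^{-1}(B)$ has its inertia group in $N$, so none is horizontal for $\sM$. If $\sM=\sA\cap g\sA$, this means that none of them dominates the base of the Stein factorization of $\psi_g$. A general leaf of $\sM$ is therefore disjoint from $\pi^{-1}(B)$. By Lemma \ref{l.leaves}, its image is the required subtorus.
\end{proof}

\begin{example}
The hypothesis $\dim X\geq2r$ cannot be weakened to $\dim X\geq2r-1$. Let $X$ be the double cover of a smooth cubic threefold branched along a smooth quartic section. It is a simply-connected Calabi--Yau threefold of Picard number one. The preimages of general lines form a two-dimensional family of smooth elliptic curves with trivial normal bundle, and they meet every hypersurface.
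\end{example}

\end{document}
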